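# Exact low-density equation of state of a molecular condensate in a Bose gas

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study the ground state of a dilute gas of bosonic atoms that bind into diatomic molecules. We start from the $N$-body Schrödinger operator and make no ansatz. Apart from boundedness and finite range of the interactions, we assume only that no larger cluster is energetically preferred, with an arbitrarily small margin. We prove that the equation of state is that of a Bose gas of molecules with the exact four-body coupling constant, and that the atomic condensate fraction tends to zero. In boxes of any fixed number of healing lengths, we prove complete condensation of the molecules.

---

Condensates of molecules made of bosonic atoms have been observed [1]. An early theory was given by Pricoupenko [2], in the line of Nozières and Saint James [3]. Using a Gaussian ansatz and a pseudo-potential of scattering length $a>0$, he found a weakly interacting gas of molecules with coupling constant $g_{\rm mol}=6g$, where $g=4\pi\hbar^2a/m$. He left open both the comparison with molecule-molecule scattering and the stability against deeper bound states.

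Later work treated the phase diagram with effective models [4] and solved the four-body problem numerically, for fermionic [5] and bosonic [6] atoms. For fermionic atoms, a diagrammatic expansion relates the equation of state to the exact molecular scattering length [7], without bounds on the remainder. The rigorous derivation of a pair condensate in [8] assumes the BCS approximation and gives the Born coupling constant.

Proofs from the full Hamiltonian concern structureless bosons. For repulsive forces they give the energy [9,10], condensation on the scale of the healing length [11], and much more [12]. Attraction is covered only when it is shallow or narrow [13], the general case being regarded as a major open problem [14]. All these proofs exclude a two-body bound state.

In this Letter we derive the equation of state and the condensation of the molecular gas from the atomic Hamiltonian, for an attraction of any strength. We know of no earlier proof of either statement. The main new ingredient is a proof that encounters of five or more atoms are negligible. It uses only the stability of the molecules, and no sign condition on the forces.

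We set $\hbar^2/2m=1$ and consider

$$H=-\sum_i\Delta_i+U,\qquad U=\sum_{i<j}v(x_i-x_j)+\sum_{i<j<k}w(x_i,x_j,x_k).\tag{1}$$

Both potentials are bounded, $v$ is radial, and $w$ is symmetric and translation invariant. Each vanishes when two of its atoms are more than one length unit apart. We suppose that $-2\Delta+v$ has a normalized ground state $\phi>0$ of energy $E_0=-2\kappa^2<0$. Then $\phi\propto e^{-\kappa r}/r$ for $r>1$. We put $K=H-NE_0/2$.

Let $T_R$ be the number of triples of atoms of diameter at most $R$. Our stability hypothesis is that for each $R$ there is $\delta_R>0$ such that, in free space,

$$K\ge\delta_RT_R\qquad\text{for all }N.\tag{2}$$

Thus no cluster has less energy per atom than a molecule, even after a slight three-body attraction is added. Lowest energies are the same with and without Bose symmetry, so (2) applies to any subset of the atoms. We allow a three-body force because pair forces alone typically bind a trimer with energy at most $3E_0$ [15].

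We define the coupling constant by the minimum principle for zero-energy scattering [16]. With $\phi_{ij}=\phi(x_i-x_j)$ and $\Psi_0=\phi_{12}\phi_{34}+\phi_{13}\phi_{24}+\phi_{14}\phi_{23}$,

$$g_{\rm mol}=\frac13\inf_\xi\int_{\mathbb R^9}(\Psi_0+\xi)\,K\,(\Psi_0+\xi).\tag{3}$$

The variables are $r_1=x_1-x_2$, $r_2=x_3-x_4$ and the separation $s$ of the two midpoints. The function $\xi$ is real, smooth, compactly supported and symmetric in the four atoms. The integral converges because $K\Psi_0$ decays exponentially. The value $6g$ of [2] is the choice $\xi=0$, evaluated formally with the pseudo-potential.

The gas is placed in a periodic box of side $L$, with density $n=N/L^3$. The limits below are uniform in $L$ under the stated conditions, so they include the thermodynamic limit except in (7). We prove three statements.

**(i)** Under (2), $0<g_{\rm mol}<\infty$. For even $N$ and $n\to0$, with $nL^2$ bounded away from zero, the ground state energy satisfies

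$$\frac{E(N,L)}{L^3}=\frac n2E_0+\frac{g_{\rm mol}}2\Big(\frac n2\Big)^2[1+o(1)].\tag{4}$$

**(ii)** Under (2), let $\Omega$ be the lowest eigenvalue of $K-\mu N$ over all $N$, and consider a corresponding ground state. The atomic chemical potential is thus $E_0/2+\mu$. For $\mu\to0^+$, with $\mu L^2$ bounded away from zero,

$$\frac{\Omega}{L^3}=-\frac{2\mu^2}{g_{\rm mol}}[1+o(1)],\qquad n=\frac{4\mu}{g_{\rm mol}}[1+o(1)].\tag{5}$$

The number of atoms with zero momentum obeys

$$N_{\rm at}\le CN\mu\ln^3(1/\mu).\tag{6}$$

Let $N_{\rm mol}$ be the expectation of the sum, over pairs $i<j$, of the projectors on $L^{-3/2}\phi_{ij}$. If $\mu L^2$ is also bounded above, then

$$N_{\rm mol}\ge[1-o(1)]\,N/2.\tag{7}$$

**(iii)** For any $v,w$ as in (1), there is a constant $C_*$ such that $H+C_*T_{3R_*}$ satisfies (2) for every large $R_*$. Its coupling constant is at least $cR_*$. If $K\ge0$ for all $N$, then $H+\epsilon T_{3R_*}$ satisfies (2) for every $\epsilon>0$.

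The condition $K\ge0$ is necessary for (4), since otherwise well separated clusters have lower energy. By (iii), hypothesis (2) is therefore optimal up to an arbitrarily weak perturbation.

The proof has six steps. Steps one and two give a priori bounds, and step three gives the upper bound. Step four eliminates rare encounters, and steps five and six give the lower bound.

Throughout, wave functions are real, $\mu$ is small and $\ell=\mu^{-1/3}\ll L$. Positive constants $c,C$ may depend on the potentials and on the bounds imposed on $\mu L^2$. We fix a smooth nonincreasing $\chi$, equal to 1 on $[0,1]$, to 0 on $[2,\infty)$, and strictly between these values on $(1,2)$.

The first step removes the binding energy locally, and does not use (2). For a pair $A=\{i,j\}$ with $r_A=x_i-x_j$ shorter than $\ell$, let $Z_A$ be its midpoint and $Y$ the set of other atoms. With $R_*\ge100$ large, put

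$$d_A=\min\{{\rm dist}(Z_A,Y),\ell\},\qquad\theta_A=\chi(8|r_A|/d_A)\,[1-\chi(d_A/R_*)].$$

For longer pairs put $\theta_A=0$. Note that $|\nabla\theta_A|\le C/d_A$.

We call $A$ a *bond* if $\theta_A>0$, that is, if $|r_A|<d_A/4$ and $d_A>R_*$. Every other atom is then at least $7d_A/8$ away from both partners. Hence the partners are each other's nearest neighbors, bonds are disjoint, and a bond interacts with no other atom.

We call $A$ a *dimer* if $|r_A|\le d_A/100$ and $d_A\ge2R_*$. For a dimer, $\theta_A=1$ and $\nabla\theta_A=0$. An atom in no dimer is *loose*, and $\Lambda$ is the number of loose atoms. We write $T=T_{3R_*}$.

Define $V_i=-\theta_A(\nabla\ln\phi)(x_i-x_j)$ if $i$ belongs to a bond $A=\{i,j\}$, and $V_i=0$ otherwise. With $D=\nabla+V$, integration by parts gives

$$\langle K\rangle=\int\big(|D\Psi|^2+W\Psi^2\big),\qquad W=\sum_{\rm bonds}W_A+\kappa^2N'+U',\tag{8}$$

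$$W_A=v+2\kappa^2-2\theta_A^2|\nabla\ln\phi|^2-2\,{\rm div}_r(\theta_A\nabla\ln\phi).$$

Here $N'$ counts the atoms in no bond and $U'$ is their interaction energy. An interacting pair that is not a bond has a third atom within $R_*$ of its midpoint, so $|U'|\le CT$. Each $W_A$ is bounded. For $d_A\ge2R_*$, it vanishes when $|r_A|<d_A/8$, and elsewhere it is at least $2\kappa^2(1-\theta_A^2)-C/d_A$.

A bond contributes $2|D_r\Psi|^2+\frac12|\nabla_Z\Psi|^2$ to $|D\Psi|^2$, where $D_r=\nabla_r-\theta_A\nabla\ln\phi$. Fix $Z_A$ and $Y$ with $d=d_A\ge2R_*$, and set

$$\zeta(r)=\tfrac\kappa2\,\theta_A\,[1-\chi(r)]\min\{1,e^{\kappa(r-d/100)}\}.$$

Expanding $\int|D_r\Psi-\zeta\hat r\Psi|^2\ge0$ on the ball $r<d/4$ gives

$$\int|D_r\Psi|^2\ge\int\big[2\theta_A(\kappa+1/r)\zeta-\zeta^2-\zeta'-2\zeta/r\big]\Psi^2.$$

The bracket is at least $-Ce^{-\kappa d/100}$ for $r<2$. It is nonnegative for $2<r<d/100$, and at least $\frac34\kappa^2\theta_A^2-C/d$ beyond. In this last region its sum with $W_A$ exceeds $\kappa^2/2$ when $R_*$ is large. There are at most $T$ bonds with $d_A<2R_*$. Therefore

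$$\langle K\rangle\ge\frac12\int|D\Psi|^2+\frac{\kappa^2}4\langle\Lambda\rangle-C\langle T\rangle-C\sum_A\langle\theta_A^2e^{-\kappa d_A/100}\rangle.\tag{9}$$

To absorb the last term, we introduce the pair amplitude at fixed $Y$ and the basic positive quantity of the proof:

$$u_A(Z)=\Big(\int\theta_A^2\Psi^2d^3r\Big)^{1/2},\qquad\mathcal A=\int|D\Psi|^2+\langle\Lambda+T\rangle.$$

Since $|\nabla u_A|^2\le\int|\nabla_Z(\theta_A\Psi)|^2d^3r$, we have

$$\sum_A\int|\nabla u_A|^2\,dZ\,dY\le C\mathcal A.\tag{10}$$

Moreover $u_A$ vanishes within $R_*$ of $Y$. Following Dyson [9], consider a ray from an atom of $Y$ inside its Voronoi cell. Along it, Cauchy–Schwarz gives $u_A(t)^2\le R_*^{-1}\int t'^2|\nabla u_A|^2dt'$. Hence, for any $f\ge0$,

$$\sum_A\langle\theta_A^2f(d_A)\rangle\le\frac{C\mathcal A}{R_*}\int_{R_*}^\infty f(t)t^2dt+Nf(\ell).\tag{11}$$

For large $R_*$, Eqs. (9) and (11) give

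$$c\,\mathcal A\le\langle K\rangle+C_*\langle T\rangle+\mu^2N.\tag{12}$$

Let $M_r$ count the atoms that have at least two others within distance $r$. Such an atom is loose or belongs to a dimer with $d_A<2r$. Equation (11) gives an upper bound on $\langle M_r\rangle$, and a tiling by cubes of diameter at most $r$ gives a lower bound:

$$N-CL^3/r^3\le\langle M_r\rangle\le C(1+r^3/R_*)\,\mathcal A\qquad(r<\ell/2).\tag{13}$$

All constants so far are independent of $R_*$.

These bounds already give (iii). Counting atoms in cubes of diameter 1 shows that $T_R\le C_R(T+M_R)$. Apply (12) and (13) to a fixed compactly supported state, and let $L\to\infty$ and then $\mu\to0$. This gives $K+C_*T\ge c_RT_R$ in free space. If $K\ge0$, a convex combination gives (2) for $K+\epsilon T$.

Next take $r=Cn^{-1/3}$ and $\mu=cn$ in (13), so that $\langle M_r\rangle\ge N/2$ and $r<\ell/2$. Then (12) gives $\langle K+C_*T\rangle\ge cR_*nN$ at low density. Once (4) is proved, this means $g_{\rm mol}\ge cR_*$. From now on $R_*$ is fixed.

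We also need the internal state of a bond. Put $\tilde u_A=\int\phi\,\theta_A\Psi\,d^3r$. The spectral gap above $E_0$ gives

$$u_A^2-\tilde u_A^2\le C\int|(\nabla_r-\nabla\ln\phi)(\theta_A\Psi)|^2d^3r.$$

The vector in the integrand is $\theta_AD_r\Psi$ plus a bounded multiple of $\Psi$ that vanishes for dimers. Hence

$$\sum_A\int(u_A^2-\tilde u_A^2)\,dZ\,dY\le C\mathcal A.\tag{14}$$

In particular, the mean number of dimers longer than $b$ is at most $C\mathcal A+CNe^{-2\kappa b}$.

The second step shows how to split the gas without breaking its molecules. Let $p=(p_\sigma)$ be a unit vector of at most eight nonnegative Lipschitz functions on the box, with $|\nabla p|\le1/b$ and $b>3R_*$. Let $\Gamma$ be the $b$-neighborhood of the set where two components of $p$ are nonzero.

Put $\vartheta_A=\theta_A\chi(2|r_A|/b)$. To each pair with $\vartheta_A>0$, attach the normalization of the vector

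$$p_\sigma(x_i)\,p_{\sigma'}(x_j)\,[1-\vartheta_A(1-\delta_{\sigma\sigma'})].$$

Its norm before normalization is bounded below, because $p(x_i)\cdot p(x_j)\ge1/2$. To each remaining atom attach $p(x_i)$. The tensor product of all these vectors has Lipschitz components $j_{\boldsymbol\sigma}$, indexed by the labelings $\boldsymbol\sigma$ of the atoms. They satisfy $\sum j_{\boldsymbol\sigma}^2=1$, and atom $i$ can carry the label $\sigma$ only where $p_\sigma(x_i)>0$.

The squared gradients of the unit factors add. A factor is locally constant unless its atoms lie in $\Gamma$, and there its squared gradient is at most $Cb^{-2}+C|\nabla\theta_A|^2$. Two interacting atoms with different labels lie in $\Gamma$ and do not form a dimer, so they belong to a triple counted by $T$. Let $U_\times$ be the interaction between different labels. Then, on the support of each $j_{\boldsymbol\sigma}$,

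$$|U_\times|+\sum_{\boldsymbol\sigma'}|\nabla j_{\boldsymbol\sigma'}|^2\le C\big(b^{-2}N_\Gamma+\Lambda_\Gamma+T_\Gamma\big).\tag{15}$$

The subscript $\Gamma$ restricts a count to the atoms or triples meeting $\Gamma$.

We use this first to transfer (2) to the periodic box. Take eight functions $p_\sigma$, each supported in a cube of side $3L/4$, with $b=\tau L$ and $|\Gamma|\le C\tau L^3$. Each group of equally labeled atoms can be regarded as lying in free space, so it obeys (2). The IMS localization formula [17], averaged over translations of $p$, gives

$$\langle K\rangle\ge\delta_{3R_*}\langle T\rangle-C\tau\langle\Lambda+T\rangle-CN/(\tau L)^2.$$

Fix $\tau$ small and use $L^{-2}\le C\mu$. Together with (12), this yields for every state

$$c\,\mathcal A\le\langle K\rangle+C\mu N.\tag{16}$$

At fixed $L$, $T$ grows as $N^3$, so (16) shows that $\Omega$ is attained at a finite $N$. From now on $\Psi$ is a corresponding normalized ground state. It is positive, symmetric and translation invariant.

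Since $\Omega\le0$, we have $\langle K\rangle\le\mu N$, and hence $\mathcal A\le C\mu N$. Taking $r$ in (13) to be a small multiple of $\ell$ now gives

$$n\le C\mu,\qquad\mathcal A\le C\mu^2L^3,\qquad\Omega\ge-C\mu^2L^3.\tag{17}$$

By translation invariance, a region $\Gamma$ carries at most $C\mu^2|\Gamma|$ of each part of $\mathcal A$.

We shall also need the number $\nu_r$ of atoms in a ball of fixed radius $r\ge1$. Suppose $\nu_r\ge k\ge3$. If $k\le C_0r^3$, with $C_0$ a large constant, cut the ball into at most $\max\{1,k/4\}$ pieces of diameter at most $r'=Crk^{-1/3}\ge1$. At least $k/2$ of its atoms are then counted by $M_{r'}$. If $k>C_0r^3$, cut it into pieces of diameter at most 1. By convexity they contain at least $ck^3/r^6\ge ck^2/r^3$ triples.

In both cases (13) and (17) give ${\rm Prob}(\nu_r\ge k)\le C\mu^2r^6/k^2$. Therefore

$$\langle\nu_r^{9/5}\,\mathbf 1(\nu_r\ge3)\rangle\le C\mu^2r^6.\tag{18}$$

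The third step is the upper bound, for arbitrary even $N$. Fix $\xi$ and let $q$ be the integral in (3). Put $b=n^{-1/10}$ and $\phi_b=\chi(2|r|/b)\phi$. For small $n$, $\xi$ vanishes unless its four atoms have diameter less than $b$.

Our trial function is $JG$. Here $G$ is the sum, over all partitions of the atoms into pairs and quartets, of the product of $\phi_b$ for each pair and $\xi$ for each quartet. The other factor is $J=\prod_i[1-\chi(t_i/4b)]$, where $t_i$ is the distance from atom $i$ to its fourth nearest neighbor. Integration by parts gives

$$\int JG\,K\,(JG)=\int J^2\,GKG+\int|\nabla J|^2G^2.\tag{19}$$

Link two atoms when their distance is at most $b$. Then $G$ factorizes over the connected components and $K$ is additive over them. Where $J>0$, components have at most four atoms, and $G$ vanishes if one of them is odd. Removing atoms can only increase $J$. Removing a component of at most four atoms, centered more than $20b$ from all the others, leaves $J$ unchanged.

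Let $I_N=\int J^2G^2$. Keeping only the configurations in which atom 1 belongs to such a remote pair, we find

$$I_N\ge(N-1)(L^3-CNb^3)\|\phi_b\|^2I_{N-2}.\tag{20}$$

In the first term of (19), pair components contribute at most $CNe^{-cb}I_N$. For a quartet, $GKG$ differs from the integrand of (3) by $O(e^{-cb})$. Its integral over connected relative configurations is thus $q+o(1)$, and the integral of its modulus is bounded. The center of the quartet is remote except on a volume $CNb^3=o(L^3)$. By (20), quartets contribute at most

$$\binom N4I_{N-4}L^3[q+o(1)]\le\frac{N^2}{24L^3}[\max(q,0)+o(1)]\,I_N.$$

Where $J>0$, each atom has a bounded number of others within $8b$. So $|\nabla J|^2$ is at most $Cb^{-2}$ times a sum, over atoms with $t_i<8b$, of $J^2$ with its $i$-th factor omitted. If $G\ne0$, such an atom lies in a union of components with $2k=6$ or $8$ atoms and diameter at most $Cb$. The square of its factor in $G$ integrates to at most $CL^3b^{3k-3}$. The second term of (19) is therefore at most

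$$Cb^{-2}\sum_{k=3,4}N^{2k}L^3b^{3k-3}I_{N-2k}\le CL^3(n^3b^4+n^4b^7)I_N=o(n^2)L^3I_N.$$

Optimizing over $\xi$, we obtain

$$E(N,L)-NE_0/2\le\tfrac18[\max(g_{\rm mol},0)+o(1)]\,n^2L^3.\tag{21}$$

If $g_{\rm mol}\le0$, choosing $n$ to be a large multiple of $\mu$ would contradict the bound on $\Omega$ in (17). So $g_{\rm mol}>0$, and the choice $n\simeq4\mu/g_{\rm mol}$ gives

$$\Omega\le-2\mu^2L^3[1-o(1)]/g_{\rm mol}.\tag{22}$$

The fourth step shows that isolated triples and encounters of five atoms are rare in the ground state. It rests on the identity

$$\int f\Psi\,(K-\mu N-\Omega)\,f\Psi=\langle|\nabla f|^2\rangle,\tag{23}$$

valid for Lipschitz $f$ and familiar from Agmon estimates [17]. We combine it with the bound $K-\mu N\ge\Omega$, which holds for every subset of the atoms.

For a triple $P$ and $r\ge1$, take

$$f_P=\chi({\rm diam}\,P/r)\,[1-\chi({\rm dist}(P,\text{other atoms})/3r)].$$

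On its support, $P$ does not interact with the other atoms. Three atoms alone always include a loose one, so (16) gives $K-3\mu\ge c$ for them. Then (23) yields $c\langle f_P^2\rangle\le\langle|\nabla f_P|^2\rangle$. The triples with $f_P\ne0$ are disjoint, and each contains a loose atom. Summing over $P$, we get

$$\big\langle\#\{\text{triples of diameter}\le r\text{ with no other atom within }6r\}\big\rangle\le Cr^{-2}\mu^2L^3.\tag{24}$$

Now let $T_R^{(5)}$ count the triples contained in some set of five atoms of diameter at most $R$. We claim that, for each fixed $R\ge1$,

$$\langle T_R^{(5)}\rangle=o(\mu^2L^3).\tag{25}$$

The idea is to detect an encounter by a function $F$ with small gradient, and then to apply (2) to the atoms around it. We build $F$ from a nearly superharmonic function.

Introduce the effective positions $\tilde x_i=x_i+\sum_{A\ni i}\theta_A(Z_A-x_i)$, which coincide for the two atoms of a dimer. If $k\neq i$ is not bonded to $i$, then

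$$|\tilde x_i-x_i|\le\tfrac17|x_i-x_k|\le\tfrac15|\tilde x_i-\tilde x_k|.$$

So if a ball contains at least three effective positions, the concentric ball of twice the radius contains the true ones.

For a set $P$ of atoms, let $\rho_P^2$ be the sum of the squared distances to their centroid. Let $\tilde\rho_P$ be the same quantity for the effective positions. We choose $s_0>0$ small, then $t_0\ge2R$ large, then $\lambda\ge t_0^2$ large, and finally let $\mu\to0$. Constants do not depend on these parameters. With $\beta=9/25$, define

$$S=\sum_{|P|=5}h_P\omega_P,\qquad h_P=\frac{(1+\tilde\rho_P^2)^{-7/5}}{(1+\tilde\rho_P^2/t_0^2)^{3}},\qquad\omega_P=\prod_{i\in P}\chi(|\tilde x_i|/\lambda)^{2/\beta}.$$

Let $S'\ge S$ be the sum of $h_P$ over the sets with all $|\tilde x_i|<2\lambda$, and put $\eta=t_0^{-2}(S'/s_0)^\beta$.

To estimate $\eta$, group the sets according to $t\le(1+\tilde\rho_P^2)^{1/2}<2t$, with $t=1,2,4,\dots$ up to $C\lambda$. Each set in a group lies in one of $C(\lambda/t)^3$ balls of radius $3t$. Subadditivity of $x^\beta$ and (18), with $5\beta=9/5$, give

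$$\langle S'^\beta\rangle\le C\mu^2\lambda^3\sum_tt^{3-126/125}(1+t^2/t_0^2)^{-27/25}\le C\mu^2\lambda^3\,t_0^{2-1/125}.$$

We can therefore fix $t_0$ so that $\langle\eta\rangle\le\mu^2\lambda^3$.

Let $\partial$ denote derivatives with respect to the effective positions, and $\|\cdot\|_1$ the sum of the moduli of all entries. For $k=1,2$ we have $|\partial^kh_P|\le Ch_P$ and $|\partial^k\omega_P|\le C\lambda^{-k}\omega_P^{1-k\beta/2}$. For $0<\gamma<1$, Hölder's inequality gives

$$\sum_Ph_P\omega_P^{1-\gamma}\le(S+s_0)(S'/s_0)^\gamma.$$

The terms with a derivative on $\omega_P$ are thus at most $C\eta^{1/2}(S+s_0)$ in $\partial S$, and at most $C\eta(S+s_0)$ in $\partial^2S$. For the vector field $B=\partial S/(S+s_0)$, it follows that

$$\|B\|_1^2+\|\partial^2S\|_1/(S+s_0)\le C(1+\eta).\tag{26}$$

Only atoms with $|x_i|<4\lambda$ have $B_i\ne0$. Let $\Lambda'$ count the loose atoms in that ball.

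Suppose first that $\Lambda'=0$. On the relevant atoms, the Jacobian $\partial\tilde x/\partial x$ is then the orthogonal projector $\Pi$ on rigid displacements of the dimers. The symmetry of $S$ gives $\Pi B=B$. Hence $B\cdot V=0$, $\nabla\ln(S+s_0)=B$, and

$${\rm div}\,B={\rm tr}(\Pi\,\partial^2S)/(S+s_0)-|B|^2.$$

Write $\tilde\rho_P=|\Pi_P\tilde x|$, where $\Pi_P$ projects on the relative coordinates of $P$. A dimer contributes $9/5$ to ${\rm tr}(\Pi\Pi_P)$ if both its atoms are in $P$, and $6/5$ if only one is. The five atoms are distributed as $2+2+1$, $2+1+1+1$ or $1+1+1+1+1$, so the trace is at least $24/5$. Therefore

$${\rm tr}\big[\Pi\,\partial^2(1+\tilde\rho_P^2)^{-7/5}\big]=\frac{14}5\,\frac{\frac{24}5|\Pi\Pi_P\tilde x|^2-(1+\tilde\rho_P^2)\,{\rm tr}(\Pi\Pi_P)}{(1+\tilde\rho_P^2)^{17/5}}\le0.$$

Derivatives of the denominator of $h_P$ add at most $Ch_P/t_0^2$. Since $S/(S+s_0)\le(S'/s_0)^\beta$, we conclude that ${\rm tr}(\Pi\,\partial^2S)\le C\eta(S+s_0)$.

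If $\Lambda'\ge1$, we use only (26) and the fact that each row of the Jacobian has at most three nonzero blocks, all bounded. In both cases, almost everywhere,

$$|B|^2\le-{\rm div}\,B+2B\cdot V+C(\eta+\Lambda'),$$

$$|\nabla\ln(S+s_0)|^2\le|B|^2+C(\eta+\Lambda').$$

Integration by parts gives

$$\langle-{\rm div}\,B+2B\cdot V\rangle=2\int\Psi\,B\cdot D\Psi\le\tfrac12\langle|B|^2\rangle+2\int\sum_{|x_i|<4\lambda}|D_i\Psi|^2.$$

With (17), we obtain a Hardy-type bound whose constant is independent of $s_0$:

$$\langle|\nabla\ln(S+s_0)|^2\rangle\le C\mu^2\lambda^3.\tag{27}$$

Put $s_1=(1+4R^2)^{-7/5}/8$ and

$$F=\min\Big\{1,\frac{\ln(1+S/s_0)}{\ln(1+s_1/s_0)}\Big\}.$$

Then $F=1$ whenever five atoms of diameter at most $R$ include one with $|x_i|\le\lambda/2$. For small $s_0$, we also have $F^2\le\min\{1,S/s_0\}\le t_0^2\eta$.

Split the gas with two labels and $b=\lambda^{19/20}$, taking $p_1=1$ for $|x|\le\lambda$ and $p_1=0$ for $|x|\ge\lambda+2b$. Sum (23) over $f=Fj_{\boldsymbol\sigma}$. Apply (2) to the inner group, $K-\mu N\ge\Omega$ to the outer group, and (15) to the errors. For $\mu\le b^{-2}$, this gives

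$$c\,\delta_R\frac{\lambda^3}{L^3}\langle T_R^{(5)}\rangle\le\langle|\nabla F|^2\rangle+\langle\Lambda_\Gamma+T_\Gamma\rangle+b^{-2}\langle F^2\nu_{4\lambda}\rangle.$$

Here $|\Gamma|\le C\lambda^2b$, and $F^2\nu\le\lambda^{3/2}F^2+\lambda^{-6/5}\nu^{9/5}\mathbf 1(\nu\ge3)$. Equations (17), (18) and (27) yield

$$c\,\delta_R\limsup_{\mu\to0}\frac{\langle T_R^{(5)}\rangle}{\mu^2L^3}\le\frac1{\ln^2(1+s_1/s_0)}+\lambda^{-1/20}+t_0^2\lambda^{-2/5}+\lambda^{-1/10}.$$

Letting $\lambda\to\infty$ and then $s_0\to0$ proves (25).

The fifth step concerns four atoms alone, with $\ell=\infty$ and $\rho^2=r_1^2/2+r_2^2/2+s^2$. For a symmetric function $\Phi$ of the relative coordinates, put

$$e[\Phi]=|D\Phi|^2+W\Phi^2,\qquad e_+[\Phi]=|D\Phi|^2+\Lambda\Phi^2.$$

Dimers contribute nothing to $W$, so $|e|\le Ce_+$.

At large $\rho$, a term $\phi(r_1)\phi(r_2)$ and its gradient are $O(e^{-c\rho})$ unless $|r_1|,|r_2|\le\rho/200$. In that case both pairs are dimers and $D$ annihilates the term. Thus $e_+[\Psi_0]\le Ce^{-c\rho}$. Since $e[\Phi]-\Phi K\Phi={\rm div}(\Phi D\Phi)$, definition (3) gives by density

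$$\int e[\alpha\Psi_0+\xi]\ge3g_{\rm mol}\,\alpha^2\tag{28}$$

for real $\alpha$ and all symmetric $\xi\in H^1$ of compact support.

Let $R$ be large and $\mathcal O=\{s:R\le|s|\le2R\}$. Let $\mathcal E$ be the set of configurations with $R\le\rho\le3R$ in which the midpoints of some bond and of the other two atoms differ by a vector of $\mathcal O$. We claim that

$$\int_{\rho<R}e[\Phi]+Ca_R\ge\frac{g_{\rm mol}-C/R}{|\mathcal O|}\int_{\mathcal E}\Phi^2,\qquad a_R=\int_{R/2<\rho<4R}e_+[\Phi].\tag{29}$$

Consider the tube $|r_1|,|r_2|\le R/20$, $R/2\le|s|\le3R$. Both pairs have $\theta=1$ there. Writing $\Phi=\phi(r_1)\phi(r_2)f$, we have $|D\Phi|^2\ge\phi(r_1)^2\phi(r_2)^2|\nabla f|^2$.

The weight $\phi^2$ obeys a Poincaré inequality on large balls, uniformly in the radius. This follows from the one on the ball of radius 2 and the radial bound $\int_1^bz^2e^{-2\kappa r}dr\le\kappa^{-2}\int_1^bz'^2e^{-2\kappa r}dr$, valid for $z(1)=0$. The tube is a product, so its Poincaré constant is at most $CR^2$. Let $\alpha$ be the weighted mean of $f$. By symmetry it is the same for the three pairings.

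In the shell $R\le\rho\le3R$, a configuration outside the three tubes has $\Lambda\ge1$, and $\Psi_0$ is exponentially small there. Hence

$$\int_{R\le\rho\le3R}(\Phi-\alpha\Psi_0)^2\le CR^2a_R+C\alpha^2e^{-cR}.\tag{30}$$

Taking $\xi=\chi(\rho/R)(\Phi-\alpha\Psi_0)$ in (28), and using (30) for the gradient of the cutoff, gives

$$(3g_{\rm mol}-Ce^{-cR})\,\alpha^2\le\int_{\rho<R}e[\Phi]+Ca_R.$$

On the other hand, $\int_{\mathcal E}\Psi_0^2\le3|\mathcal O|+Ce^{-cR}$. The inequality $(x+y)^2\le(1+1/R)x^2+(1+R)y^2$ and (30) then give

$$|\mathcal O|^{-1}\int_{\mathcal E}\Phi^2\le3\alpha^2(1+C/R)+Ca_R.$$

These two bounds prove (29).

The sixth step is the lower bound for the gas. As in Yin's work on structureless bosons [13], we treat isolated collisions separately. Call a quartet *isolated* if $\rho_P<4R$ and no other atom is within $20R$ of its centroid. Its contributions to $V$, $W$ and $\Lambda$ are then those of four atoms alone. Call it *active* if in addition $\rho_P<R$. Let $\mathcal D$ be the part of $\int|D\Psi|^2$ carried by atoms in no active quartet.

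We first bound the part of $W$ outside active quartets. Bonds with $d_A\ge R/20$ contribute at least $-C\Lambda/R$. Every other negative term is bounded and is attached to a triple of diameter at most $R/10$ that lies in no active quartet. Each triple is used a bounded number of times.

If no other atom is within $6R/10$ of such a triple, it is counted in (24). Otherwise it belongs to a quartet with $\rho_P<R$. This quartet is not isolated, so the triple is counted by $T^{(5)}_{21R}$. By (24) and (25), this part of $W$ has expectation at least $-[C/R+o(1)]\mu^2L^3$.

Next we apply (29) to each isolated quartet, with its centroid and the other atoms fixed, and drop the kinetic energy of the centroid. Fix a large integer $k$. An isolated quartet consists of any one of its atoms and that atom's three nearest neighbors. The errors $a_R$ for $R=10^k,10^{k+1},\dots,10^{2k}$ are therefore bounded by disjoint parts of $\mathcal A$. For one of these finitely many values of $R$, they total at most $\mathcal A/k$.

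Choose this $R$, and let $\mathcal N$ count the isolated quartets in $\mathcal E$. For small $\mu$ we obtain

$$\langle K\rangle\ge\frac{g_{\rm mol}-C/R}{|\mathcal O|}\langle\mathcal N\rangle+\mathcal D-\frac Ck\mu^2L^3.\tag{31}$$

It remains to bound $\langle\mathcal N\rangle$, which we do by a variant of the cell method of [10]. Put $b=\ell/R$, and tile the box by equal cubes $Q$ of side between $R\ell$ and $2R\ell$. Given $Y$, let $\mathcal Z$ be the set of midpoints of those pairs of $Y$ that have length at most $R/10$ and no other atom of $Y$ closer than $3b$ to the midpoint.

For $z\in\mathcal Z$, let $\bar u_z$ be the mean of $u_A$ over $z+\mathcal O$. Let $u_{Q(z)}$ be its root mean square over the cube containing $z$. A bond with midpoint in $z+\mathcal O$ completes an isolated quartet in $\mathcal E$, and each quartet arises at most twice. So

$$\frac{2\langle\mathcal N\rangle}{|\mathcal O|}\ge\sum_A\int dY\sum_{z\in\mathcal Z}\bar u_z^2.\tag{32}$$

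The balls of radius $b$ around the points $z$ are disjoint. Compare $\bar u_z$ with the mean over its ball by the Sobolev inequality $\|u-\text{mean}\|_6\le C\|\nabla u\|_2$. Compare that mean with $u_{Q(z)}$ by the Poincaré inequality on the tripled cube. This gives

$$\sum_z(\bar u_z-u_{Q(z)})^2\le C\Big(\frac1R+\frac{R^5}\ell\Big)\int|\nabla u_A|^2dZ.\tag{33}$$

Let $m_Q$ count the dimers with midpoint in $Q$, $|r_A|\le R/10$ and $d_A\ge3b$. Then

$$\sum_A\int dY\sum_zu_{Q(z)}^2\ge\sum_Q\frac{\langle m_Q(m_Q-1)\rangle}{|Q|}\ge\frac{\langle\sum_Qm_Q\rangle^2}{L^3}-\frac N{(R\ell)^3}.$$

By (13) with $r=4b$, and by (14), the mean of $\sum_Qm_Q$ is at least $N/2-C(\mu+R^{-3})N$. In (32) we now use

$$\bar u_z^2\ge(1-R^{-1/2})u_{Q(z)}^2-R^{1/2}(\bar u_z-u_{Q(z)})^2.$$

With (10), (17) and (33), this gives for small $\mu$

$$\frac{2\langle\mathcal N\rangle}{|\mathcal O|}\ge\frac{N^2}{4L^3}-CR^{-1/2}\mu^2L^3.$$

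Inserting this in (31) and completing the square, we arrive at

$$\frac\Omega{L^3}\ge-\frac{2\mu^2}{g_{\rm mol}}+\frac{g_{\rm mol}}8\Big(n-\frac{4\mu}{g_{\rm mol}}\Big)^2+\frac{\mathcal D}{L^3}-\frac Ck\mu^2.\tag{34}$$

Since $k$ is arbitrary, (22) and (34) prove (5). They also give $\mathcal D\le C\mu^2L^3/k$. For any $N$ we have $E(N,L)-NE_0/2\ge\Omega+\mu N$. The choice $\mu=g_{\rm mol}n/4$, together with (21), proves (4).

We now turn to condensation. By (14), the probability that a given atom has no neighbor within $b$ is at most $C(\mu+e^{-2\kappa b})$. The remaining part of $\Psi$ is supported, in the position of that atom, on a fraction at most $Cnb^3$ of the box. Cauchy–Schwarz gives $N_{\rm at}/N\le C(\mu+e^{-2\kappa b}+nb^3)$. The choice $b=\kappa^{-1}\ln(1/\mu)$ proves (6).

For the molecules we use the idea of Lieb and Seiringer [11], that the kinetic energy is concentrated in a small region. If ${\rm dist}(Z,Y)>2R$, the bond $A$ is in no active quartet and $|\nabla\theta_A|\le C/R$. This region contributes at most $C\mathcal D+CR^{-2}\langle\Lambda\rangle$ to (10). Its complement has volume at most $CNR^3$.

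Let $\bar u_A$ be the mean of $u_A$ over the box. The Sobolev inequality $\|u_A-\bar u_A\|_2\le C\|\nabla u_A\|_{6/5}$ and Hölder's inequality on the two regions give

$$\sum_A\int(u_A-\bar u_A)^2dZ\,dY\le CL^2\big[k^{-1}+(nR^3)^{2/3}\big]\mu^2L^3.$$

If $\mu L^2$ is bounded, the left side is therefore $o(N)$. Since $0\le\tilde u_A\le u_A$, Eq. (14) shows that $\sum_A\int(u_A-\tilde u_A)^2=o(N)$ as well. Also $\sum_A\int u_A^2\ge(N-\langle\Lambda\rangle)/2$. Finally, positivity of $\Psi$ and $\phi$ gives

$$N_{\rm mol}\ge\sum_A\int dY\,L^{-3}\Big(\int\tilde u_A\,dZ\Big)^2\ge\frac N2-o(N),$$

which is (7).

We close with three remarks. First, the picture of [2] as a weakly interacting gas of molecules is exact at low density whenever the molecules are stable in the sense of (2), with $6g$ replaced by (3). By (iii), no formula for $g_{\rm mol}$ in terms of the pair potential alone can hold, in keeping with the few-body calculations [6].

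Second, the results concern true ground states. They allow an arbitrarily shallow molecule, but they do not cover the bare pseudo-potential or gases with more deeply bound trimers. There the molecular phase can at best be metastable.

Third, the proof gives no rate in (4), and it says nothing about the excitation spectrum. The Lee-Huang-Yang correction and condensation in the thermodynamic limit, now available for structureless repulsive bosons [12], remain to be proved for molecules.

---

[1] Z. Zhang, L. Chen, K.-X. Yao, and C. Chin, Nature **592**, 708 (2021).

[2] L. Pricoupenko, *A toy model for molecular condensates in Bose gases*, arXiv preprint (June 2000).

[3] P. Nozières and D. Saint James, J. Physique **43**, 1133 (1982).

[4] L. Radzihovsky, J. Park, and P. B. Weichman, Phys. Rev. Lett. **92**, 160402 (2004); M. W. J. Romans, R. A. Duine, S. Sachdev, and H. T. C. Stoof, Phys. Rev. Lett. **93**, 020405 (2004); S. Basu and E. J. Mueller, arXiv:cond-mat/0507460.

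[5] D. S. Petrov, C. Salomon, and G. V. Shlyapnikov, Phys. Rev. Lett. **93**, 090404 (2004).

[6] J. P. D'Incao, J. von Stecher, and C. H. Greene, Phys. Rev. Lett. **103**, 033004 (2009); A. Deltuva, arXiv:1107.3956.

[7] X. Leyronas and R. Combescot, arXiv:0706.3774.

[8] C. Hainzl and R. Seiringer, arXiv:1105.1100.

[9] F. J. Dyson, Phys. Rev. **106**, 20 (1957).

[10] E. H. Lieb and J. Yngvason, Phys. Rev. Lett. **80**, 2504 (1998). They conjectured that a positive scattering length and the absence of many-body bound states suffice for their formula. Hypothesis (2) is a molecular version of that condition, with a margin.

[11] E. H. Lieb and R. Seiringer, Phys. Rev. Lett. **88**, 170409 (2002).

[12] S. Fournais and J. P. Solovej, Ann. Math. **192**, 893 (2020); G. Basti, M. Brooks, S. Cenatiempo, A. Olgiati, and B. Schlein, arXiv:2609.25314; OpenAI, *Ground-state condensation in the dilute hard-sphere gas*, preprint (2026), github.com/openai/math.

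[13] J. O. Lee, arXiv:0803.0533; J. Yin, arXiv:0808.4066.

[14] L. Reichmann and A. Triay, arXiv:2607.00859, Introduction.

[15] L. W. Bruch and K. Sawada, Phys. Rev. Lett. **30**, 25 (1973), where sufficient conditions are given.

[16] L. Spruch and L. Rosenberg, Phys. Rev. **116**, 1034 (1959).

[17] H. L. Cycon, R. G. Froese, W. Kirsch, and B. Simon, *Schrödinger Operators* (Springer, 1987), Chap. 3; S. Agmon, *Lectures on Exponential Decay of Solutions of Second-Order Elliptic Equations* (Princeton, 1982). The IMS formula states that $K=\sum jKj-\sum|\nabla j|^2$ for real Lipschitz functions with $\sum j^2=1$.
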